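\documentclass[10pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}
\newtheorem{obs}{Observation}
\newtheorem{theorem}{Theorem}

\newcommand{\bvh}{\textsc{Minimum Area Hierarchy}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\side}{\operatorname{side}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Top}{\mathsf{Top}}
\newcommand{\Cross}{\mathsf{Cross}}
\newcommand{\Bad}{\mathsf{Bad}}

\begin{document}

\title{Enclosing Boxes by Hierarchies of Minimum Surface Area}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Given $n$ axis-aligned boxes in $\mathbb{R}^3$, the \bvh\ problem asks for a binary tree on the boxes that minimizes the total surface area of the bounding boxes of its internal nodes. This is the standard objective for bounding volume hierarchies in ray tracing, and optimizing it has long been believed to be NP-hard. We prove that it is NP-hard even to approximate within any constant factor. Unless NP has randomized quasi-polynomial time algorithms, no polynomial-time algorithm has ratio $o(\log\log n/\log\log\log n)$. Both results hold for pairwise-disjoint boxes. We also give a deterministic polynomial-time algorithm with ratio $O((\log\log n)^2)$. Under the same assumption, the best possible ratio is therefore $(\log\log n)^{\Theta(1)}$.
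\end{abstract}

\section{Introduction}

A ray tracer has to find, for a very large number of rays, the objects of a scene that they hit. The usual tool is a bounding volume hierarchy: the objects are grouped recursively, each group is enclosed in a box, and a ray skips every group whose box it misses. The probability that a random line meets a box is proportional to the surface area of the box. The total surface area of all boxes thus measures the expected work per line. This measure, known as the \emph{surface area heuristic}, goes back to Goldsmith and Salmon~\cite{gs} and MacDonald and Booth~\cite{mb}.

We study the resulting optimization problem. The input is a list $\mathcal P$ of $n\ge2$ axis-aligned, possibly degenerate boxes in $\mathbb{R}^3$ with rational coordinates. A \emph{hierarchy} is a binary tree $T$ whose leaves are the boxes of $\mathcal P$. For a node $u$, let $B(u)$ be the smallest axis-aligned box that contains all leaves below $u$. For a box with side lengths $a,b,c$ we drop a factor of two and write $\area(B)=ab+bc+ca$. The goal is to minimize
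\[
 \cost(T)=\sum_{u\text{ internal}}\area(B(u)).
\]
We refer to this as the \bvh\ problem and denote its optimum by $\OPT$. In practice a leaf may hold several objects and is charged its area once per object, and internal nodes and leaves carry different positive constant weights. Splitting each leaf into an arbitrary binary tree shows that this changes the optimum by a constant factor only, so our results apply to that version as well.

Many construction methods have been proposed, including greedy top-down splitting~\cite{wald}, agglomerative clustering~\cite{gu}, and exhaustive optimization of small subtrees~\cite{ka}; see the survey by Meister et al.~\cite{survey}. Popov et al.~\cite{popov} showed how to optimize a single split in polynomial time, and noted that the construction of optimal hierarchies remains open. The problem is believed to be NP-hard~\cite{ka,survey}. We know of no proof of this, and of no non-trivial approximation guarantee for general inputs.

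Guarantees are known for several related questions. Agarwal et al.~\cite{boxtrees} constructed hierarchies whose worst-case time for box and point queries is close to the best bound possible in terms of $n$. For ray shooting in subdivisions of space, constant-factor approximations of surface area measures were given by Aronov and Fortune~\cite{af} for triangulations and by Br\"onnimann and Glisse~\cite{bg} for octrees. These structures may cut objects, which a hierarchy may not. Closest to our problem, Eppstein~\cite{eppstein} gave a constant-factor approximation for the hierarchical clustering of points in the plane with minimum total perimeter of the convex hulls. Abrahamsen and Halperin~\cite{ah} asked for the complexity of a variant with volume in place of area.

Our results, listed in Table~\ref{tab}, are as follows.
\begin{itemize}
\item \textit{Hardness}: In Section~\ref{sec:hard} we show that no constant ratio is possible unless $\mathrm P=\mathrm{NP}$, and that under a stronger assumption the ratio must grow almost as fast as $\log\log n$.
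\item \textit{Approximation}: In Section~\ref{sec:alg} we obtain the ratio $O((\log\log n)^2)$ by rounding a linear program. We make no assumption on the sizes, shapes or overlaps of the boxes.
\end{itemize}

\begin{table}[h]
\centering
\caption{Ratios of polynomial-time algorithms for \bvh}\label{tab}
\begin{tabular}{|l|c|c|}\hline
 & Ratio & Assumption\\\hline
Lower bound & larger than every constant & $\mathrm P\neq\mathrm{NP}$\\\hline
Lower bound & $\Omega(\log\log n/\log\log\log n)$ & $\mathrm{NP}\not\subseteq\mathrm{BPTIME}(2^{\log^{O(1)}n})$\\\hline
Upper bound & $O((\log\log n)^2)$ & none\\\hline
\end{tabular}
\end{table}

\section{Hierarchies and networks}\label{sec:net}

Both bounds rest on a translation of hierarchies into Steiner networks on dyadic boxes. Logarithms are to base two. Note that $\OPT$ is at least the area of the bounding box of $\mathcal P$, that $\sum_{P\in\mathcal P}\area(P)\le2\,\OPT$, and that deleting boxes does not increase $\OPT$.

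Fix a coordinate axis, an interval $I_0$ on it, and a square $Q_0$ in the perpendicular plane. A \emph{cell} in \emph{column} $s$ and \emph{row} $j$ is a box $I\times Q$, where $I$ arises from $I_0$ by $s$ halvings and $Q$ arises from $Q_0$ by passing $j$ times to a quadrant. Its \emph{weight} is $w(I\times Q)=|I|\cdot\side(Q)$. A \emph{step} leads from a cell to a subcell in the next column or in the next row, and it halves the weight. A \emph{chain} is a sequence of steps that starts at the \emph{root cell} $I_0\times Q_0$. A set $N$ of cells \emph{reaches} a cell if it contains all cells of a chain ending there. Given a set of cells called \emph{terminals}, a \emph{network} is a set $N$ that reaches all of them, and $w(N)$ is its total weight.

A box is \emph{dyadic} if each of its three projections arises from that of the root cell by repeated halving. Its \emph{hull} is the smallest cell containing it.

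\begin{lemma}\label{lem:tonet}
If $T$ is a hierarchy on dyadic boxes, then their hulls have a network of weight at most $9w(I_0\times Q_0)+64\cost(T)$.
\end{lemma}
\begin{proof}
For a node $u$, take the last column and the last row whose cells are at least as long as $B(u)$ in every direction. Let $\mathcal C(u)$ consist of the cells in this column and row that contain a box below $u$. There are at most eight of them, each has weight at most $4\area(B(u))$, and every box below $u$ lies in one of them. For a leaf, $\mathcal C(u)$ consists of the hull.

Each cell of $\mathcal C(u)$ lies in a cell of $\mathcal C(u')$, where $u'$ is the parent of $u$. Join the two by any sequence of steps. As the weights halve, the cells after the first have total weight at most $4\area(B(u'))$. Each internal node is charged for at most 16 such sequences. Finally, add the root cell and join it to the at most eight cells of the root of $T$.
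\end{proof}

\begin{lemma}\label{lem:totree}
Let $\mathcal F$ be a finite set of boxes and $R\in\mathcal F$. Suppose that for every $P\in\mathcal P$ there is a sequence in $\mathcal F$ from $R$ to $P$ in which each box arises from its predecessor by halving some of the three projections. Then we can compute in polynomial time a hierarchy of cost at most $26\sum_{D\in\mathcal F}\area(D)+\sum_{P\in\mathcal P}\area(P)$.
\end{lemma}
\begin{proof}
A box has at most $3^3-1$ successors. Take a search tree from $R$ and process it bottom-up. At a box $D$, merge in any order the hierarchies of its children and the input boxes equal to $D$. Each merge creates one node of area at most $\area(D)$.
\end{proof}

\section{NP-Hardness Results}\label{sec:hard}

In this section we reduce from vertex cover in hypergraphs. We first prepare a gap version of that problem, and a way to split a random vertex into two bit strings. In the reduction, one string is read from the position of a cell along the axis, and the other from its position in the perpendicular plane. Throughout, $q\ge16$ is a power of two. The final gap will be $\Omega(q)$.

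\subsection{Hypergraphs and Labelings}

The first lemma is due to Dinur, Guruswami and Khot~\cite{dgk}; see also~\cite{dgkr}. We repeat its short proof because we need to know how the size and the degree depend on $q$. It uses two known results.

\begin{itemize}
\item \textit{Label cover}~\cite{almss,raz,feige}. There is a constant $\gamma>0$ with the following property. For every $g\ge1$, a 3-SAT formula of size $\nu$ can be turned in time $\nu^{O(g)}$ into a biregular bipartite graph on $Y\cup Z$ with degrees at most $5^g$, and maps $\pi_{yz}:\Sigma\to\Sigma'$ on its edges, where $|\Sigma|=7^g$. If the formula is satisfiable, some assignment $\sigma$ satisfies $\pi_{yz}(\sigma_y)=\sigma_z$ on all edges. Otherwise, every assignment satisfies at most a $2^{-\gamma g}$ fraction of them.
\item \textit{Intersecting families} (\cite{dgkr}, Lemma~2.5 of the arXiv version and its proof). Suppose that any $s$ members of a family of subsets of $\Sigma$, repetitions allowed, have at least $\tau$ common elements. Let $d=1-1/s-p>0$. A random set that contains each element independently with probability $p$ belongs to the family with probability at most $e^{-2\tau d^2}/(1-e^{-2sd^2})$.
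\end{itemize}

\begin{lemma}\label{lem:hyper}
From a 3-SAT formula of size $\nu$ we can construct, in time $\nu^{O(\log q)}2^{q^{O(1)}}$, a hypergraph with edges of size at most $4q$ and maximum degree $\Delta\le2^{q^{O(1)}}$, whose number $|V|$ of vertices is a power of two and at least $q^{16q}$. If the formula is satisfiable, there is a vertex cover of size at most $|V|/q$. Otherwise, every vertex cover has size at least $|V|/4$.
\end{lemma}
\begin{proof}
Choose $g=O(\log q)$ with $2^{-\gamma g}<1/(3q^6)$ and $7^g\ge16q$. The vertices are the pairs $(y,f)$ with $y\in Y$ and $f:\Sigma\to\{0,\dots,q-1\}$. For any $y,y'$ with a common neighbor $z$, we let $(y,f_1),\dots,(y,f_{2q}),(y',f'_1),\dots,(y',f'_{2q})$ form an edge if
\[
 \pi_{yz}\Bigl(\bigcap_i\supp f_i\Bigr)\cap\pi_{y'z}\Bigl(\bigcap_i\supp f'_i\Bigr)=\emptyset .
\]
Repeated functions and $y=y'$ are allowed. The bounds on size and degree are immediate. If $\sigma$ satisfies all constraints, the vertices $(y,f)$ with $f(\sigma_y)=0$ form a cover.

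Now suppose that an independent set contains half of the vertices. Call $y$ \emph{good} if the set contains at least a quarter of the vertices $(y,f)$. At least a third of $Y$ is good. For $s=2q$, $p=1-1/q$ and $\tau=q^3$, the bound on intersecting families is at most $2qe^{-q/2}<1/4$. Hence every good $y$ has $2q$ functions in the independent set whose supports intersect in a set $S_y$ of size less than $q^3$. By independence, $\pi_{yz}(S_y)$ meets $\pi_{y'z}(S_{y'})$ for all good neighbors $y,y'$ of $z$. Give each good $y$ a random value in $S_y$, and each $z$ a random value in $\pi_{y'z}(S_{y'})$ for one good neighbor $y'$, if there is one. In expectation this satisfies at least a $1/(3q^6)$ fraction of the constraints, so the formula is satisfiable.

Finally, we add isolated vertices until $|V|$ is a power of two. This at most doubles $|V|$.
\end{proof}

Put $m=2^{4q}\Delta$ and $\eta=1/100$. A \emph{product set} is a set $X\times X'$ with $X,X'\subseteq\{0,1\}^\mu$. We call a labeling $\lambda:\{0,1\}^\mu\times\{0,1\}^\mu\to V$ \emph{mixing} if, for every $v\in V$ and every union $U$ of at most $m$ product sets, uniformly random strings $r,u$ satisfy
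\begin{equation}\label{eq:mix}
 \Bigl|\Pr[(r,u)\in U\text{ and }\lambda(r,u)=v]-\frac{\Pr[(r,u)\in U]}{|V|}\Bigr|\le\frac{\eta}{|V|}.
\end{equation}
The two standard constructions of two-source extractors~\cite{cg} have this property.

\begin{lemma}\label{lem:mix}
There is an explicit mixing labeling with $\mu=\Theta(m\log|V|)$. For a suitable $\mu=\Theta(\log(m|V|))$, a random labeling is mixing with probability at least $2/3$. In both cases $\mu\ge\log q$.
\end{lemma}
\begin{proof}
Let $M=2^\mu$. For the first claim, identify $V$ with a field and $\{0,1\}^\mu$ with $V^{2m+16}$, and let $\lambda$ be the inner product. For each non-trivial additive character $\chi$, the matrix $\chi(\lambda(r,u))$ has orthogonal rows, so its norm is $\sqrt M$. Expanding the condition $\lambda(r,u)=v$ in characters bounds the left side of~\eqref{eq:mix} by $M^{-1/2}$ for a single product set. By inclusion and exclusion, the bound for $U$ is $2^m|V|^{-m-8}\le\eta/|V|$.

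For a random labeling and a fixed pair $(v,U)$, Hoeffding's inequality shows that~\eqref{eq:mix} fails with probability at most $2\exp(-2\eta^2M^2/|V|^2)$. There are at most $|V|\,2^{2Mm}$ pairs, so it suffices that $M$ is at least a large constant times $m|V|^2$.
\end{proof}

\subsection{Enclosing Disjoint Boxes}

\subsubsection{Reduction}

Fix a hypergraph as in Lemma~\ref{lem:hyper}, a mixing labeling $\lambda$, and a vertex $v_0\in V$. Let $H=8q$, and take a complete $q$-ary tree whose leaves have height $1$ and whose root has height $H$. It has $q^{H-i}$ nodes of height $i$. In this subsection, a \emph{node} is always a node of this tree. We describe cells by two kinds of addresses.

\begin{itemize}
\item A \emph{column address} $\xi$ is a bit string that specifies successive halvings of $I_0$. For each node $t$, in preorder, it contains $q\mu$ idle bits followed by two strings $r_t,r'_t\in\{0,1\}^\mu$. Let $L(t)$ be the set of positions of these idle bits, let $\alpha(t)=\max L(t)$, and let $\beta(t)=\alpha(t)+2\mu$. The total length is $\ell=O(\mu q^H)$.

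\item A \emph{row address} $\zeta$ specifies successive quadrants of $Q_0$. A \emph{narrow} digit selects one of the two lower quadrants, and a \emph{wide} digit selects any of the four. For $i=1,\dots,H$, stage $i$ of the address consists of $\mu$ narrow digits forming a string $u_i$, then $\log q$ wide digits, then $\mu$ idle narrow digits, and then $\mu$ narrow digits forming a string $u'_i$. A last stage $H+1$ has only the wide and the idle digits. Let $j_i$ be the position of the last idle digit of stage $i$, and let $J=j_{H+1}=O(\mu H)$.
\end{itemize}

Idle bits and digits take all their values, like the others. For a pair $(\xi,\zeta)$, we write $(s,j)$ for the cell given by the first $s$ bits of $\xi$ and the first $j$ digits of $\zeta$. A node $t$ of height $i$ has the \emph{label} $\lambda(r_t,u_i)$, and it is \emph{active} if $\lambda(r'_t,u'_i)=v_0$. It is \emph{complete} if the labels of the active nodes among $t$ and its ancestors include all vertices of some edge of the hypergraph.

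For every pair $(\xi,\zeta)$ that has a complete node, we take the first complete node $t$ in preorder and make $(\beta(t),J)$ a terminal. This cell determines the labels and the activity of all nodes up to $t$. Hence distinct terminals have disjoint interiors. The terminals are the input boxes of our instance.

We choose $I_0=[0,2^\ell]$ and $Q_0=[0,1]^2$, and measure weights and areas in units of $2^\ell$. Then the root cell has weight one, and every cell $D$ in the columns $0,\dots,\ell$ has $\area(D)\le3w(D)$. If $W$ is the minimum weight of a network, Lemmas~\ref{lem:tonet} and~\ref{lem:totree} give
\begin{equation}\label{eq:equiv}
 (W-9)/64\le\OPT\le81W .
\end{equation}

Only cells given by addresses can contain a terminal, so we disregard all others. Let $\omega_j=2^k$, where $k$ is the number of wide digits among the first $j$. Thus $\omega_j$ is non-decreasing and equals $q^i$ on the idle digits of stage $i$. For uniformly random addresses, a cell $D$ in column $s$ and row $j$ equals $(s,j)$ with probability $w(D)/\omega_j$. Therefore
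\begin{equation}\label{eq:weight}
 w(N)=\E_{\xi,\zeta}\sum_{(s,j)\in N}\omega_j .
\end{equation}

\subsubsection{Satisfiable formulas}

Think of a chain that descends in column $\beta(t)$, where $t$ has height $i$. It learns the label of $t$ just before the rows become $q$ times more expensive, and it learns whether $t$ is active only after it has paid for $\mu$ of these rows. A small vertex cover allows it to stop early for most labels.

\begin{lemma}\label{lem:yes}
If the hypergraph has a vertex cover $S$ with $|S|\le|V|/q$, then $W=O(\mu q^H)$.
\end{lemma}
\begin{proof}
For every $(\xi,\zeta)$, put all cells $(s,0)$ into $N$. For every node $t$, of height $i$ say, also add
\begin{itemize}
\item[(a)] the cells of column $\beta(t)$ down to the end of $u_i$;
\item[(b)] if the label of $t$ is in $S$, the further cells of this column down to the end of $u'_i$;
\item[(c)] if moreover $t$ is active, the rest of this column and all cells $(s,J)$ with $s\ge\beta(t)$.
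\end{itemize}
If $t$ is complete, then $t$ or one of its ancestors is active and has its label in $S$. So $N$ is a network.

Each cell added in (b) or (c) determines whether the respective condition holds. We can thus evaluate~\eqref{eq:weight} rule by rule. Row $0$ contributes $\ell+1=O(\mu q^H)$. For a node of height $i$, rule (a) contributes $O(\mu q^{i-1})$. By~\eqref{eq:mix}, rule (b) applies with probability at most $2/q$, and then it contributes at most $3\mu q^i$. Over all nodes, (a) and (b) give $O(H\mu q^{H-1})=O(\mu q^H)$. Rule (c) applies with probability at most $2/|V|\le2q^{-2H}$, and then it contributes at most $(J+\ell)q^{H+1}=O(\mu q^{2H+1})$. As there are at most $2q^{H-1}$ nodes, its total is $O(\mu q^H)$ as well.
\end{proof}

\subsubsection{Unsatisfiable formulas}

Let $N$ be any network, and write $w(N)=\varepsilon\mu q^{H+1}$. Choose $\xi$, $\zeta$ and a leaf $t_1$ independently and uniformly at random, and let $t_i$ be the ancestor of $t_1$ of height $i$. Note that the bits of $t_i$ precede those of $t_h$ when $h<i$. For $1\le i\le H$ we define the following events.
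\begin{itemize}
\item $\Top_i$: some cell $(s,j_i)$ with $\min L(t_i)\le s\le\beta(t_1)$ is reached.
\item $\Cross_i(j)$: for every $s\in L(t_i)$, the network contains a cell $(s,j')$ with $j_i\le j'\le j$.
\item $\Bad$: some $\Cross_i(J)$ holds, or some cell $(s,J)$ is reached.
\end{itemize}
The event $\Cross_i(j)$ depends on $\xi$ only through its first $\alpha(t_i)$ bits.

\begin{obs}\label{obs:cross}
If $\Top_i$ fails and a cell $(s,j)$ with $\alpha(t_i)<s\le\beta(t_1)$ and $j\ge j_i$ is reached, then $\Cross_i(j)$ holds.
\end{obs}
Indeed, the chain to this cell leaves row $j_i$ before the columns $L(t_i)$, and afterwards it visits each of them. We first show that in a light network all these events are rare.

\begin{lemma}\label{lem:rare}
We have $\sum_{i=1}^H\Pr[\Top_i]\le4\varepsilon q$ and $\Pr[\Bad]\le2\varepsilon$.
\end{lemma}
\begin{proof}
For $1\le i\le H+1$, let $c_i$ be the number of cells $(s,j)\in N$ with $j>j_i-\mu$. These cells have $\omega_j\ge q^i$. Summing a geometric series in~\eqref{eq:weight} yields
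\[
 \sum_{i=1}^{H+1}q^i\,\E[c_i]\le2\varepsilon\mu q^{H+1}.
\]
Now fix $\xi$ and $\zeta$. If $\Top_i$ holds, the last $\mu$ cells of the corresponding chain are counted by $c_i$. Their columns lie in the range of positions of the subtree of $t_i$, or among the $\mu$ positions before it. A column has this property for at most two nodes of height $i$. So $\Top_i$ has probability at most $2c_i/(\mu q^{H-i})$. The sets $L(t)$ are disjoint, so $\Cross_i(J)$ has probability at most $c_i/(\mu q^{H+1-i})$. If a cell $(s,J)$ is reached, then $c_{H+1}/\mu\ge1$. Taking expectations and adding gives both bounds.
\end{proof}

\begin{lemma}\label{lem:no}
If every vertex cover has size at least $|V|/4$, then $W\ge\mu q^{H+1}/30$.
\end{lemma}
\begin{proof}
Call a subset of an edge a \emph{piece}. We keep track of the pieces that can be assembled out of reach of the network by changing the end of $\xi$. Given $\xi,\zeta,t_1$, let $\mathcal K_i$ be the set of pieces $X$ that have a \emph{witness}, that is, a column address $\xi'$ such that
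\begin{itemize}
\item $\xi'$ agrees with $\xi$ on the first $\alpha(t_i)$ bits;
\item $\Top_i$ fails for $(\xi',\zeta)$; and
\item for $(\xi',\zeta)$, every vertex of $X$ is the label of an active node among $t_1,\dots,t_i$.
\end{itemize}
Put $\mathcal L_i=\{\emptyset\}\cup\mathcal K_1\cup\dots\cup\mathcal K_{i-1}$ and
\[
 Z_i=\{v\in V\mid\text{for some }X\in\mathcal L_i,\ X\cup\{v\}\text{ is a piece that is not in }\mathcal K_i\}.
\]
Let $F_i$ be the event that $\Top_i$ holds or $\Cross_h(j_i)$ holds for some $h<i$. By Lemma~\ref{lem:rare},
\begin{equation}\label{eq:up}
 \sum_{i=1}^H\Pr[F_i]\le4\varepsilon q+2\varepsilon H=20\varepsilon q .
\end{equation}
We bound this sum from below in three steps.

\smallskip\noindent\emph{Step 1: if $\Bad$ fails, then $\sum_i|Z_i|\ge q|V|$.}
First, no $\mathcal K_i$ contains an edge. Otherwise $t_1$ is complete for the witness $\xi'$, so some terminal $(s,J)$ of $(\xi',\zeta)$ with $s\le\beta(t_1)$ is reached. If $s\le\alpha(t_i)$, this is also a cell of $(\xi,\zeta)$. If $s>\alpha(t_i)$, Observation~\ref{obs:cross} gives $\Cross_i(J)$ for $\xi'$, and hence for $\xi$. In both cases $\Bad$ holds.

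Let $S$ be the set of vertices that lie in more than $4q$ of the $8q$ sets $Z_i$. Suppose that an edge misses $S$. It has at most $4q$ vertices, so we can greedily give them distinct indices and then number them $v_1,\dots,v_k$ so that the indices satisfy $i_1<\dots<i_k$ and $v_a\notin Z_{i_a}$. By induction on $a$, we get $\{v_1,\dots,v_a\}\in\mathcal K_{i_a}$. For $a=k$ this is a contradiction. Thus $S$ is a vertex cover, and $\sum_i|Z_i|\ge4q|S|\ge q|V|$.

\smallskip\noindent\emph{Step 2: if $t_i$ is active and its label $v$ lies in $Z_i$, then $F_i$ holds.}
Suppose that $F_i$ fails, and let $X\in\mathcal L_i$ be such that $X\cup\{v\}$ is a piece. We show that $X\cup\{v\}\in\mathcal K_i$, which contradicts $v\in Z_i$. If $X=\emptyset$, then $\xi$ itself is a witness. Otherwise $X\in\mathcal K_h$ for some $h<i$, with a witness $\xi'$. As $\beta(t_i)<\alpha(t_h)$, the node $t_i$ is active with label $v$ for $\xi'$ too. It remains to check that $\Top_i$ fails for $\xi'$. Suppose that a reached cell $(s,j_i)$ of $(\xi',\zeta)$ makes it hold. If $s\le\alpha(t_h)$, then $\Top_i$ holds for $\xi$. If $s>\alpha(t_h)$, then Observation~\ref{obs:cross}, applied with index $h$, gives $\Cross_h(j_i)$ for $\xi'$, and hence for $\xi$. Both are impossible, since $F_i$ fails.

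\smallskip\noindent\emph{Step 3: $\Pr[F_i]\ge\E|Z_i|/|V|-3\eta$.}
Condition on $t_1$. The family $\mathcal L_i$ depends on $\zeta$ only through the stages before $i$, so it does not depend on $u_i$ or $u'_i$. The family $\mathcal K_i$ does not depend on $r_{t_i}$ or $r'_{t_i}$. For each $v$ there are at most $m$ sets $X$ such that $X\cup\{v\}$ is a piece. Consequently, when everything but $(r_{t_i},u_i)$ is fixed, the event $v\in Z_i$ is a union of at most $m$ product sets. The same is true when everything but $(r'_{t_i},u'_i)$ is fixed.

Let $E_i$ be the event that the label of $t_i$ lies in $Z_i$. Apply~\eqref{eq:mix} to $(r_{t_i},u_i)$, sum over $v$, and average over the remaining choices. This gives $\Pr[E_i]\ge\E|Z_i|/|V|-\eta$. Next, fix everything but $(r'_{t_i},u'_i)$. The label of $t_i$ is then fixed, so $E_i$ is a union of at most $m$ product sets. The event $F_i$ involves only the rows up to $j_i$. It does not depend on $u'_i$ and is therefore a single product set. Using~\eqref{eq:mix} twice and Step~2 in between, and averaging again, we get
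\[
 \frac{\Pr[E_i]-\eta}{|V|}\le\Pr[E_i,\ t_i\text{ active}]\le\Pr[F_i,\ t_i\text{ active}]\le\frac{\Pr[F_i]+\eta}{|V|},
\]
which proves Step~3.

\smallskip
Steps~1 and~3 and Lemma~\ref{lem:rare} give $\sum_i\Pr[F_i]\ge(1-2\varepsilon)q-24\eta q$. Together with~\eqref{eq:up} this yields $22\varepsilon\ge0.76$, so $\varepsilon>1/30$.
\end{proof}

It remains to choose the parameter $q$.

\begin{theorem}\label{thm:hard}
The \bvh\ problem is NP-hard to approximate within any constant factor. Moreover, there is a constant $c>0$ such that no polynomial-time algorithm has ratio $c\log\log n/\log\log\log n$ for all large $n$, unless $\mathrm{NP}\subseteq\mathrm{BPTIME}(2^{\log^{O(1)}n})$. Both statements hold for pairwise-disjoint boxes.
\end{theorem}
\begin{proof}
By~\eqref{eq:equiv} and Lemmas~\ref{lem:yes} and~\ref{lem:no}, we have $\OPT=O(\mu q^H)$ if the formula is satisfiable, and $\OPT=\Omega(\mu q^{H+1})$ otherwise, with absolute constants. Given the hypergraph and $\lambda$, the instance is built by listing all $2^{O(\mu q^{8q})}$ pairs of addresses.

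For constant $q$, the number $m$ is constant, and the explicit labeling has $\mu=O(\log\nu)$. The reduction is then deterministic and polynomial, and its gap $\Omega(q)$ can be made arbitrarily large.

For the second statement, choose $q=\Theta(\log\log\nu/\log\log\log\nu)$ and use a random labeling. Then $\mu=O(\log q\log\nu+q^{O(1)})$ and $q^{8q}$ are both $\log^{O(1)}\nu$. The running time and the number $n$ of boxes are thus at most $2^{\log^{O(1)}\nu}$, and $q=\Omega(\log\log n/\log\log\log n)$.

To make the boxes disjoint, shrink each one about its center by a factor of two. Every side of every bounding box changes by a factor of at most two, so the gap remains $\Omega(q)$.
\end{proof}

Every box is the bounding box of a triangle, so the theorem also holds for scenes of pairwise-disjoint triangles.

\section{An Approximation Algorithm}\label{sec:alg}

In this section we first approximate the lightest network, with a ratio that depends only on the number of columns. We then round an arbitrary input so that $O(\log n)$ columns suffice, and combine one network for each axis into a hierarchy.

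\subsection{Computing a Light Network}

Suppose that there are at most $n$ terminals, all in columns and rows at most $\ell$. We only consider the at most $n(\ell+1)^2$ cells that contain a terminal. We solve the usual flow relaxation of the directed Steiner tree problem: choose values $x(D)\ge0$ that minimize $\mathrm{LP}=\sum_Dw(D)x(D)$, such that for each terminal there is a unit flow along steps from the root cell to the terminal that sends at most $x(D)$ through each cell $D$. Every network has weight at least $\mathrm{LP}$.

Let $\kappa=\lfloor\log(\ell+1)\rfloor+1$ and $\delta=1/(2\kappa)$, and choose $\theta\in[0,\delta)$. A \emph{window} is a set $U=\{s-p+1,\dots,s\}\subseteq\{0,\dots,\ell\}$ of columns whose length $p$ is a power of two dividing $s+1$. There are $\kappa$ possible lengths. For a cell $D$ in column $s$ and for $s'\le s$, let $x_{s'}(D)$ be the value of the cell in column $s'$ and in the same row that contains $D$; put $x_{s'}(D)=0$ for $s'<0$. We build a set $N$ by applying two rules to every window $U$, with length $p$ and last column $s$, and to every cell $D=I\times Q$ in column $s$.

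\begin{itemize}
\item \textit{Rule 1.} If $\sum_{s-3p<s'\le s}x_{s'}(D)\ge\delta$, add $D$.
\item \textit{Rule 2.} Let $\bar x(D)=\frac1p\sum_{s'\in U}x_{s'}(D)$ and $\sigma(D)=\sum_{Q'\supsetneq Q}\bar x(I\times Q')$. We say that $D$ is \emph{marked} for $U$ if the interval $(\sigma(D),\sigma(D)+\bar x(D)]$ contains a point of $\theta+\delta\mathbb Z$. In this case, add all cells $I'\times Q$ with $I'\subseteq I$ in the columns $s,\dots,s+p$.
\end{itemize}

\begin{lemma}\label{lem:cost}
We can find in polynomial time a value $\theta$ for which $w(N)\le10\kappa^2\,\mathrm{LP}$.
\end{lemma}
\begin{proof}
Let $\mathrm{LP}_{s'}$ be the contribution of column $s'$ to $\mathrm{LP}$. Cutting a cell perpendicularly to the axis preserves the total weight. Hence the sum of $w(D)x_{s'}(D)$ over the cells $D$ of any column $s\ge s'$ is at most $\mathrm{LP}_{s'}$.

For one window, Rule~1 thus adds weight at most $\delta^{-1}\sum_{s-3p<s'\le s}\mathrm{LP}_{s'}$. For a uniformly random $\theta$, a cell $D$ is marked with probability at most $\bar x(D)/\delta$, and then it adds weight at most $2p\,w(D)$. So Rule~2 adds at most $2\delta^{-1}\sum_{s'\in U}\mathrm{LP}_{s'}$ in expectation. All windows of one length together add at most $5\,\mathrm{LP}/\delta$ in expectation, and there are $\kappa$ lengths. The set $N$ changes at only polynomially many values of $\theta$, so we can try all outcomes.
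\end{proof}

\begin{lemma}\label{lem:feasible}
For every $\theta$, the set $N$ is a network.
\end{lemma}
\begin{proof}
Fix a terminal in column $t$ and row $J$. For $s\le t$ and $j\le J$, write $(s,j)$ for the cell in column $s$ and row $j$ that contains it. Decompose its flow into a probability distribution on chains. Let $F(s,j)$ be the probability that the chain visits row $j$ in some column up to $s$. This function is non-decreasing in $s$ and non-increasing in $j$. We have $F(-1,j)=F(s,J+1)=0$, and for $0\le s\le t$ and $0\le j\le J$,
\begin{equation}\label{eq:flow}
 F(s,j)-F(s-1,j)\le x(s,j),\qquad F(s,j)-F(s,j+1)\le x(s,j).
\end{equation}
For a window $U\subseteq\{0,\dots,t\}$, let $G_U(j)$ be the average of $F(s,j)$ over $s\in U$. We call row $j$ marked for $U$ if $(\max U,j)$ is marked for $U$. We use the following fact repeatedly.
\begin{quote}
$(*)$ If $G_U(j)\ge\delta$, then some row $j'\ge j$ with $G_U(j')>G_U(j)-\delta$ is marked for $U$.
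\end{quote}
To see this, take the first $j''\ge j$ with $G_U(j''+1)\le G_U(j)-\delta$. By the second inequality in~\eqref{eq:flow}, the values $\bar x$ in the rows $j,\dots,j''$ add up to at least $\delta$, so one of these rows is marked.

\smallskip\noindent\emph{Growing windows.}
Let $2^a\le t+1<2^{a+1}$, so that $a+1\le\kappa$. For $0\le k\le a$ put $U_k=\{0,\dots,2^k-1\}$. By the first inequality in~\eqref{eq:flow}, Rule~1 adds every cell $(2^k-1,j)$ with $G_{U_k}(j)\ge\delta$. We claim that for each $k$, some cell $(2^k-1,j)$ with $G_{U_k}(j)\ge1-k\delta$ is reached. For $k=0$ take the root cell. If the claim holds for $k<a$, then $(*)$ gives a marked row $j'\ge j$ with $G_{U_k}(j')\ge1-(k+1)\delta\ge\delta$. We descend to it by Rule~1 and follow it to column $2^{k+1}-1$ by Rule~2. As $G_{U_{k+1}}\ge G_{U_k}$, the claim follows.

\smallskip\noindent\emph{Shrinking windows.}
For $0\le k\le a$, let $s_k+1$ be the largest multiple of $2^k$ that is at most $t+1$. Write $G_k$ for the function $G_U$ of the window $U$ of length $2^k$ that ends at $s_k$. Since $t-s_k<2^k$, Rule~2 extends a row marked for this window up to column $t$. Put $\gamma_k=2(a-k+1)\delta\le1$. We show for $k=a,a-1,\dots,0$ that there is a row $h_k\le J$ such that
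\begin{equation}\label{eq:inv}
 (s,h_k)\text{ is reached for all }s_k\le s\le t,\qquad\text{and}\qquad G_k(h_k+1)<\gamma_k .
\end{equation}
For $k=a$ the window is $U_a$, and we have reached a cell $(s_a,j)$ with $G_a(j)\ge1-a\delta\ge2\delta$. Apply $(*)$ to the last row with $G_a\ge2\delta$, and let $h_a$ be the resulting marked row. As $G_a(h_a)>\delta$, we can descend to it by Rule~1, and~\eqref{eq:inv} holds.

Now let~\eqref{eq:inv} hold for some $k\ge1$. If $G_{k-1}(h_k+1)<\gamma_{k-1}$, take $h_{k-1}=h_k$. Otherwise, apply $(*)$ to the last row with $G_{k-1}\ge\gamma_{k-1}$, and let $h_{k-1}>h_k$ be the resulting marked row. For $h_k<j\le h_{k-1}$ we have
\[
 G_{k-1}(j)-G_k(j)>(\gamma_{k-1}-\delta)-\gamma_k=\delta .
\]
Both windows lie in the range $(s_{k-1}-3\cdot2^{k-1},s_{k-1}]$. By~\eqref{eq:flow}, the values $x(s,j)$ in this range add up to more than $\delta$, so Rule~1 adds $(s_{k-1},j)$. We can therefore descend in column $s_{k-1}$ from row $h_k$ to row $h_{k-1}$, and continue by Rule~2. This proves~\eqref{eq:inv}.

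Finally, $s_0=t$, and $G_0(j)=1\ge\gamma_0$ for all $j\le J$. Hence $h_0=J$, and the terminal is reached.
\end{proof}

\subsection{Enclosing Arbitrary Boxes}

\subsubsection{Rounding the input}

From now on, a dyadic box is a product of three intervals of the form $[a2^k,(a+1)2^k]$ with $a,k\in\mathbb Z$. For $i\in\{1,2,3\}$, an \emph{$i$-rod} is a dyadic box whose two sides perpendicular to the $i$th axis are equal and not longer than the third side. A dyadic cube is a rod for all three axes. An instance with at most $n$ boxes is \emph{normal} if it consists of rods inside a $1$-rod $R$, and each side of each rod is at least $1/(4n)$ times the parallel side of $R$. We use the well-known trick of shifting a dyadic grid by one third.

\begin{lemma}\label{lem:normal}
If $\OPT>0$, we can in polynomial time enlarge the input boxes and split them into at most $64$ groups with the following property. Up to a translation and a permutation of the axes, each group is a normal instance with optimum $O(\OPT)$ and with $\area(R)=O(\OPT)$.
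\end{lemma}
\begin{proof}
Permute the axes so that the bounding box of the input has sides $L_1\ge L_2\ge L_3$. Then $0<L_1L_2\le\OPT$. For a box with sides $e_1,e_2,e_3$, put $e'_1=e_1+L_1/n$, $e'_2=e_2+L_2/n$ and $e'_3=e_3+L_2/n$. Let $e''_i$ be the maximum of $e'_i$ and the median of $e'_1,e'_2,e'_3$. For $i=1,2$, let $\Lambda_i$ be the smallest power of two greater than $6L_i$.

For an input box $P$, let $h_i$ be the smallest power of two greater than $3e''_i$. Then $\Lambda_1/(4n)\le h_1\le\Lambda_1$ and $\Lambda_2/(4n)\le h_2,h_3\le\Lambda_2$, and the two smallest $h_i$ are equal. The sets $h_i\mathbb Z$ and $\Lambda_1/3+h_i\mathbb Z$ are at distance $h_i/3>e_i$, so the $i$th projection of $P$ avoids one of them. Hence, for one of eight shifts of the dyadic grid, $P$ lies in a rod with sides $h_1,h_2,h_3$, and we enlarge $P$ to this rod. It lies in a box $R$ of the same shifted grid with sides $\Lambda_1,\Lambda_2,\Lambda_2$. For each shift, at most eight such boxes $R$ occur. We group the rods by the shift and by $R$. Clearly $\area(R)=O(L_1L_2)$.

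Let $u$ be an internal node of an optimal hierarchy, and let $e_1,e_2,e_3$ now be the sides of $B(u)$. After the enlargement, the sides of this bounding box are at most $13e''_i$. Its area is then $O(e'_1e'_2+e'_2e'_3+e'_3e'_1)=O(\area(B(u))+L_1L_2/n)$. The sum over the $n-1$ internal nodes is $O(\OPT)$, and passing to a group does not increase the optimum.
\end{proof}

\subsubsection{Combining the three directions}

The weight of a cell is a good estimate of its area only if the cell is a rod along the chosen axis. We will replace all other cells by cubes, which are paid for by the following lemma. In the next two lemmas, $\OPT$ is the optimum of the given normal instance.

\begin{lemma}\label{lem:cubes}
In a normal instance, the dyadic cubes inside $R$ that contain an input box have total area $O(\OPT+\area(R))$.
\end{lemma}
\begin{proof}
Call the median side length of a box its \emph{width}. The cubes whose side is the width of $R$ have total area $O(\area(R))$. Take an optimal hierarchy, and give its root a new parent with box $R$. Consider a cube of smaller side $h$ that contains an input box $P$. On the path to $P$ there is a node $u$ of width at most $h$ whose parent $u'$ has width greater than $h$. Charge the cube to $u$.

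Let $a$ be the longest side and $b$ the width of $B(u')$. At most $4(a/h+2)\le12a/h$ cubes of side $h$ are charged to $u$, and their area is $O(ah)$. Summing over the powers of two $h<b$ gives $O(ab)=O(\area(B(u')))$. Each $u'$ has at most two children.
\end{proof}

\begin{lemma}\label{lem:combine}
For a normal instance, we can compute in polynomial time a hierarchy of cost $O((\log\log n)^2)\cdot(\OPT+\area(R))$.
\end{lemma}
\begin{proof}
For each axis $i$, let $I_0$ be the projection of $R$ onto it, and let $Q_0$ be the smallest dyadic square containing the perpendicular projection of $R$. This root cell has weight at most $\area(R)$, and the hulls of the input boxes lie in columns and rows at most $\log(4n)$. By Lemmas~\ref{lem:tonet}, \ref{lem:cost} and~\ref{lem:feasible}, we can compute a network $N_i$ for these hulls with $w(N_i)=O((\log\log n)^2)\cdot(\OPT+\area(R))$.

For $i=1$ the root cell is $R$. For every input box $P$, take a chain in $N_1$ to its hull, and replace each cell $D$ by the smallest $1$-rod containing it. This is either $D$ or a cube inside $R$ that contains $P$. The new sequence starts at $R$. It ends at $P$ if $P$ is a $1$-rod, and at the smallest dyadic cube containing $P$ otherwise.

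Now let $i\in\{2,3\}$, and consider the input boxes that are $i$-rods but not cubes. Among their smallest enclosing dyadic cubes, call the maximal ones \emph{containers}. The containers have disjoint interiors, and each is the end of a sequence built above. For such an input box $P$ with container $C=I_C\times Q_C$, take a chain in $N_i$ to $P$, and replace each cell $D=I\times Q$ by the smallest $i$-rod containing $D\cap C$. This rod has width $b=\min(\side(Q),\side(Q_C))$ and length $\max(b,\min(|I|,|I_C|))$. So it is either a cube inside $C$ that contains $P$, or it is the slice $(I\cap I_C)\times Q$ of $D$, with $Q\subseteq Q_C$. The slices of $D$ that occur for different containers are rods with disjoint interiors, so their total area is at most $3w(D)$. The new sequence leads from $C$ to $P$, and we append it to the sequence from $R$ to $C$.

In all sequences, consecutive boxes are nested, and each side is kept or halved. Their boxes form a set $\mathcal F$ whose total area is at most $3(w(N_1)+w(N_2)+w(N_3))$ plus the area of the cubes in Lemma~\ref{lem:cubes}. The claim follows from Lemma~\ref{lem:totree}.
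\end{proof}

\begin{theorem}\label{thm:alg}
Given $n$ axis-aligned boxes in $\mathbb R^3$, we can compute in deterministic polynomial time a hierarchy of cost $O((\log\log n)^2)\cdot\OPT$.
\end{theorem}
\begin{proof}
If the bounding box of the input has area zero, every hierarchy is optimal. Otherwise, apply Lemma~\ref{lem:combine} to each group of Lemma~\ref{lem:normal}. Returning to the original boxes does not increase the cost. We join the groups by at most $63$ further nodes, each of area at most $\OPT$.
\end{proof}

\section{Concluding remarks}

We have shown that minimizing the surface area heuristic is NP-hard, and that its approximation threshold is $(\log\log n)^{\Theta(1)}$ unless NP has randomized quasi-polynomial time algorithms. We have not determined the exponent, which lies between one and two. Our rounding loses one factor $\log\log n$ in the number of window lengths and another in the threshold $\delta$.

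The algorithm solves three linear programs of polynomial size and is not meant to compete with practical builders. It would be interesting to obtain a similar ratio in near-linear time.

Our reduction uses very long and thin boxes. It also relies on the fact that splitting such a box into four thinner ones doubles the total weight, which is what makes the later rows expensive. Volume in $\mathbb R^3$ and area in $\mathbb R^2$ do not behave in this way. In particular, our proof does not answer the question of Abrahamsen and Halperin~\cite{ah} on hierarchies of minimum total volume.

\end{document}
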